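# Strong Convergence and the Optimal Spectral Gap of Hyperbolic Three-Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Laplacian of hyperbolic three-space has spectrum $[1,\infty)$. We construct closed hyperbolic three-manifolds, with volume tending to infinity, whose first nonzero eigenvalue converges to $1$. Thus their spectra have a *hard edge* at the best possible location. The manifolds come from a new model of random permutation matrices satisfying the relations of a right-angled reflection group. We deduce that the associated representations of $\mathrm{PSL}_2(\mathbb C)$ converge *strongly* to the regular representation. As an application, we prove that Brownian motion on these manifolds has a cutoff at the earliest possible time.

**Contents.** 1. Introduction. 2. Background. 3. The Hard Edge of the Spectrum. 4. Strong Convergence. 5. Application to Brownian Motion.

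## 1. Introduction

The subject of this paper is the lower edge of the spectrum of a large hyperbolic three-manifold, and the random matrices that govern it. Let $M=\Gamma\backslash\mathbb H^3$ be closed and connected, and let $0=\lambda_0<\lambda_1(M)\le\cdots$ be the eigenvalues of its Laplacian. If the injectivity radii of a sequence of such manifolds tend to infinity, then their eigenvalue counting measures, divided by volume, converge to the Plancherel measure of $\mathbb H^3$, which is supported on $[1,\infty)$. This describes the bulk. It gives $\limsup\lambda_1\le1$, but it allows outliers anywhere in $(0,1)$.

In random matrix theory, outliers are excluded by *strong convergence*, meaning convergence of operator norms. Haagerup and Thorbjørnsen [HT] proved it for independent GUE matrices, Collins and Male [CM] for Haar unitaries, and Collins, Dahlqvist and Kemp [CDK] for unitary Brownian motion. Following [CDK], we call the absence of outliers a hard edge. For geometry one needs permutation matrices, since these describe covering spaces. Bordenave and Collins [BC] proved strong convergence of independent random permutations, and Hide and Magee [HM] used it to construct closed hyperbolic surfaces with $\lambda_1\to\frac14$. See also [LM, MPvH, CGTvH] and the survey [Ma].

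In dimension three these methods have produced bundles rather than manifolds. Magee and Thomas [MT] obtained strongly convergent unitary representations of hyperbolic three-manifold groups, and hence flat bundles with nearly optimal gap. Their argument goes through right-angled Artin groups, for which the analogous statement about permutations is false in general [Ma]. For manifolds, the best gap we are aware of along a sequence with volume tending to infinity is $1-(7/32)^2$. It holds for congruence manifolds, by the Blomer–Brumley bound towards the Ramanujan conjecture [BB] and the Jacquet–Langlands correspondence. Our first theorem reaches the optimal value.

**Theorem 1.1.** *There is a sequence of closed, connected, orientable hyperbolic three-manifolds $M$, with volumes $V\to\infty$ and injectivity radii at least $c\sqrt{\log V}$, such that*
$$|\lambda_1(M)-1|\le C\,\frac{(\log\log V)^2}{\log V}.$$
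*Here $c,C>0$ are absolute constants. Each $M$ covers the reflection orbifold of the right-angled dodecahedron.*

**Remark 1.2.** We do not prove that $\lambda_1(M)\ge1$, and we make no claim about congruence covers. For any other compact right-angled polyhedron, we obtain the same lower bound for all eigenvalues that are not inherited from the base; see Proposition 3.1.

Theorem 1.1 follows from a norm bound for polynomials in random permutation matrices. Let $W$ be the reflection group of a compact right-angled polyhedron $P\subset\mathbb H^3$. Fix an interior point $o\in P$. Write $|w|$ for word length, and put $d(w)=d(o,wo)$.

**Theorem 1.3.** *For arbitrarily large $N$ there are an integer $\ell\asymp\sqrt{\log N}$ and a random action of $W$ on a set $X$ of $N$ points, with the following properties. Let $\pi$ be the resulting representation on the space $\ell^2_0(X)$ of functions of mean zero.*

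1. *No element $w\neq1$ with $|w|\le\ell$ has a fixed point.*
2. *Let $A_w$ be deterministic operators on a Hilbert space, with Hilbert–Schmidt norms $\|A_w\|_{HS}\le e^{-d(w)}$. Then, with probability $1-o(1)$,*
$$\Big\|\sum_{|w|\le\ell}A_w\otimes\pi(w)\Big\|\le(\log N)^C.\tag{1.1}$$

*The constants depend only on $P$ and $o$.*

Balls of radius $r$ in $\mathbb H^3$ have volume of order $e^{2r}$, so the triangle inequality gives only a bound exponential in $\ell$. The bound (1.1) is polynomial in $\ell$, as it is in the regular representation.

The construction has two stages. First, we attach to each face of $P$ a list of involutions in $X=\mathrm{SL}_{12}(\mathbb F_q)$, in such a way that the lists of adjacent faces commute. Second, the reflection in a face acts on $x\in X$ by an involution drawn at random from its list. The draw depends on $x$ only through a label that the adjacent reflections preserve, so the relations of $W$ hold automatically. The lists are short enough that nearby walls never have the same label. A function of low degree in the random draws can then depend appreciably on only a few nearby walls, and every other wall contributes an averaging operator.

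Several ingredients have precedents. Modifying an action along walls is in the spirit of bending [JM], and enforcing commutation through separate coordinates goes back to [CC, MT]. Our use of low-degree functions is related to Zhandry's analysis of random oracles [Z]. Cutting a word into three pieces is the method of Haagerup's inequality [Ha]. The principle that local control at scale $\log\log N$ suffices appears, for random signings of graphs, in [MOP].

The hard edge upgrades to strong convergence. Let $G=\mathrm{PSL}_2(\mathbb C)$, with regular representation $\lambda_G$, and let $R_\Gamma$ be the representation of $G$ on the mean-zero subspace $L^2_0(\Gamma\backslash G)$.

**Theorem 1.4.** *Along the sequence $M=\Gamma\backslash\mathbb H^3$ of Theorem 1.1,*
$$\|R_\Gamma(F)\|\longrightarrow\|\lambda_G(F)\|\qquad\text{for every }F\in C_c(G).$$

Section 2 collects the facts we need. Theorems 1.1 and 1.3 are proved in Section 3, and Theorem 1.4 in Section 4. In Section 5 we determine the mixing time of Brownian motion on $M$.

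## 2. Background

Throughout, $c$ and $C$ denote positive constants that depend only on $P$ and $o$ and may change from line to line.

### 2.1 Right-angled reflection groups

We refer to [D] for the following standard facts. Let $S$ be the set of reflections in the faces of $P$. The group $W$ has relations $s^2=1$, and $st=ts$ when $s$ and $t$ are adjacent. If $s\ne t$ are not adjacent, then $st$ has infinite order. The chambers $wP$ tile $\mathbb H^3$, and $c|w|\le d(w)\le C|w|$. We write $W^+$ for the orientation-preserving subgroup, $W_J$ for the subgroup generated by $J\subset S$, and $\mathrm{st}(s)$ for the set consisting of $s$ and its neighbours.

Let $H_s$ be the mirror of $s$. Its stabilizer is $W_{\mathrm{st}(s)}$, and $\bigcap_sW_{\mathrm{st}(s)}=\{1\}$. A **wall of type $s$** is a plane $gH_s$ with $g\in W$. Each wall has only one type.

In the hyperboloid model, let $e_s\in\mathbb R^{3,1}$ be a unit normal to $H_s$, and let $p_s$ be the orthogonal projection onto $\mathbb Re_s$. The group acts by $\rho(s)=1-2p_s$, and $p_sp_t=0$ for adjacent $s,t$. The numbers $4\langle e_s,e_t\rangle^2$ are squares of traces in a cocompact Kleinian group, so they are algebraic [MR, Theorem 3.1.2]. In a basis consisting of four normals, the matrices $p_s$ therefore have entries in a number field $K$.

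Call $J\subset S$ **large** if the normals $(e_s)_{s\in J}$ span $\mathbb R^{3,1}$ and cannot be split into two nonempty, mutually orthogonal families. Otherwise call $J$ **small**. A superset of a large set is large. If $J$ is large, then the $p_s$ with $s\in J$ generate the algebra $M_4(\mathbb R)$, since their products include nonzero multiples of all the maps $\langle\,\cdot\,,e_t\rangle e_s$ with $s,t\in J$.

**Lemma 2.1.** *If $J$ is small, then $W_J$ is finite or preserves a plane.*

*Proof.* Suppose that the normals do not span. Then $W_J$ fixes a vector $v\ne0$. If $v$ is spacelike, $W_J$ preserves a plane. If $v$ is timelike, $W_J$ is finite. If $v$ is null, $W_J$ acts discretely on a horosphere, and it is finite because the cocompact group $W$ has no parabolic elements.

Suppose instead that the normals span, but split into two orthogonal families. One family spans a positive definite subspace, so its reflections generate a finite group and are pairwise adjacent. The mirror of any one of them is preserved by $W_J$. $\square$

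### 2.2 Counting in hyperbolic space

If $h$ is a Laplace eigenfunction on $\mathbb H^3$ with eigenvalue $1-\nu^2$, its mean over the sphere of radius $r$ about $y$ is $\varphi_\nu(r)h(y)$, where
$$\varphi_\nu(r)=\frac{\sinh\nu r}{\nu\sinh r},\qquad\varphi_0(r)=\frac r{\sinh r}.\tag{2.1}$$
Let $\mathcal W_\ell=\{gH_s:|g|\le\ell,\ s\in S\}$.

**Lemma 2.2.** *For $\ell\ge1$, every plane $H$, and every small $J$,*
$$\sum_{H'\in\mathcal W_\ell}e^{-2d(o,H')}\le C\ell,\tag{2.2}$$
$$\sum_{|g|\le\ell}e^{-d(g)-d(go,H)}\le C\ell^2e^{-d(o,H)},\tag{2.3}$$
$$\sum_{g\in W_J,\ |g|\le\ell}e^{-d(g)}\le C\ell^2.\tag{2.4}$$

*Proof.* At most $Ce^{2r}$ walls meet the ball $B(o,r)$, which gives (2.2). The function $h=1/\cosh d(\cdot,H)$ is an eigenfunction with eigenvalue $1$. By (2.1),
$$\int_{B(o,r)}e^{-d(o,y)}h(y)\,dy=4\pi h(o)\int_0^rte^{-t}\sinh t\,dt\le Cr^2h(o).$$
The integrand on the left varies by a bounded factor on each chamber, so (2.3) follows. Finally, (2.4) follows from (2.3) and Lemma 2.1. $\square$

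For each $w\in W$, choose a geodesic segment from the interior of $P$ to the interior of $wP$ that avoids the edges of the tiling. It crosses each wall at most once, so the chambers it visits spell a reduced word. We call this the **straight word** of $w$. These chambers have bounded diameter and meet the segment in order. Hence, if $v_1,\dots,v_m$ are consecutive blocks of a straight word,
$$d(v_1)+\dots+d(v_m)\le d(v_1\cdots v_m)+C_0m\tag{2.5}$$
for a fixed constant $C_0$.

Call a pair $(g,u)$ **aligned** if $d(g)+d(u)\le d(gu)+2C_0$. In that case $go$ lies within bounded distance of the segment $[o,guo]$. An element of length at most $\ell$ therefore has at most $C\ell$ aligned factorizations.

### 2.3 Functions of low degree

Let $\Omega=\{1,\dots,k\}^{\mathcal A}$ carry the uniform measure, where $\mathcal A$ is finite. Write $\mathbb E_a$ for averaging over the coordinate $a$, and put $\nabla_a=1-\mathbb E_a$. These are commuting orthogonal projections. A Hilbert-space-valued function on $\Omega$ thus has the orthogonal Efron–Stein decomposition
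$$\Phi=\sum_{T\subset\mathcal A}\Phi_T,\qquad\Phi_T=\prod_{a\in T}\nabla_a\prod_{a\notin T}\mathbb E_a\,\Phi.$$
We say that $\Phi$ has **degree at most $D$** if $\Phi_T=0$ whenever $|T|>D$. Equivalently, $\Phi$ is a sum of functions of at most $D$ coordinates each. In this case
$$\sum_a\|\nabla_a\Phi\|^2=\sum_T|T|\,\|\Phi_T\|^2\le D\|\Phi\|^2.\tag{2.6}$$

### 2.4 Special linear groups over finite fields

Let $q$ be a large odd prime power, and put $\tau=\mathrm{diag}(-1,-1,1)$. We write $E_{ab}$ for matrix units. Every nontrivial irreducible representation of $\mathrm{SL}_n(\mathbb F_q)$ has dimension at least $(q-1)/2$; this follows from Frobenius' theorem for $n=2$ by restriction.

**Lemma 2.3.** *Suppose that a polynomial of degree at most $m\ge1$ in the entries of $n$ matrices is nonzero at some point of $\mathrm{SL}_3(\mathbb F_q)^n$. Then it vanishes on at most a proportion $Cmn/q$ of that set.*

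*Proof.* After a translation, the polynomial is nonzero at the identity. All but a proportion $C/q$ of $\mathrm{SL}_3(\mathbb F_q)$ can be written uniquely as $L\,\mathrm{diag}(a,b,1/ab)\,U$, with $L$ lower and $U$ upper unitriangular. In these coordinates, clearing denominators gives a nonzero polynomial of degree at most $Cmn$. Apply the Schwartz–Zippel lemma. $\square$

**Lemma 2.4.** *Every nontrivial irreducible character of $\mathrm{SL}_3(\mathbb F_q)$ satisfies $|\chi(\tau)|\le5\chi(1)/q$.*

*Proof.* Let $Y_{ab}$ be the space of vectors fixed by $U_{ab}=1+\mathbb F_qE_{ab}$. Every element of $U_{13}\tau$ is conjugate to $\tau$. Averaging over $U_{13}$ gives $|\chi(\tau)|\le\dim Y_{13}$.

Any two consecutive groups in the list $U_{13},U_{12},U_{32},U_{31},U_{21},U_{23}$ generate a copy of $\mathbb F_q^2$, whose nontrivial characters are permuted transitively by its normalizer. A proportion $1/(q+1)$ of these characters are trivial on the first of the two groups. As we intersect the six fixed spaces one at a time, the dimension therefore drops by at most $\chi(1)/(q+1)$ at each step. The full intersection is zero, because the six groups generate $\mathrm{SL}_3(\mathbb F_q)$. $\square$

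## 3. The Hard Edge of the Spectrum

We first deduce Theorem 1.1 from Theorem 1.3. The rest of the section constructs the random action and proves the estimate (1.1).

### 3.1 The proof of Theorem 1.1

We write actions on the right, so that $(\pi(w)f)(x)=f(x\cdot w)$. An action on $X$ defines a cover $M=X\times_{W^+}\mathbb H^3$ of the orbifold $\mathcal O=W^+\backslash\mathbb H^3$, of volume $2N\,\mathrm{vol}(P)$. The orthogonal complement of $L^2(\mathcal O)$ in $L^2(M)$ consists of the functions
$$f:\mathbb H^3\to\ell^2_0(X),\qquad f(wy)=\pi(w)f(y)\quad(w\in W^+).$$
The eigenvalues on this complement are called **new**.

**Proposition 3.1.** *For the action of Theorem 1.3, $M$ is a closed orientable manifold with injectivity radius at least $c\ell$. With probability $1-o(1)$, every new eigenvalue is at least $1-C(\log\log N)^2/\log N$.*

*Proof.* Suppose that $w\ne1$ fixes $x$ and moves a point of $gP$ by a distance $r$. Then $g^{-1}wg$ fixes $x\cdot g$, and $d(g^{-1}wg)\le r+C$. Part (1) of Theorem 1.3 gives $r\ge c\ell$. This proves the first assertion.

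Now put $r=c_1\ell$ for a small constant $c_1$, and let
$$Af(y)=e^{-r}\int_{B(y,r)}f(y')\,dy'.$$
Restriction to a fundamental domain $\mathcal D=P\cup sP$ identifies $A$ with $\sum_{w\in W^+}A_w\otimes\pi(w)$. Here $A_w$ is the operator on $L^2(\mathcal D)$ with kernel $e^{-r}\mathbf 1[d(y,wy')\le r]$. It vanishes unless $d(w)\le r+C$. Thus $\|A_w\|_{HS}\le Ce^{-d(w)}$, and only elements with $|w|\le\ell$ contribute if $c_1$ is small enough. By (1.1), $\|A\|\le(\log N)^C$ with probability $1-o(1)$.

Let $1-\nu^2$ be a new eigenvalue with $0<\nu\le1$. For $t\ge1$ we have $\nu^{-1}\sinh\nu t\ge e^{\nu t}/3$. By (2.1), $A$ multiplies the eigenfunction by
$$4\pi e^{-r}\int_0^r\frac{\sinh\nu t}{\nu}\sinh t\,dt\ge ce^{\nu r}.$$
Hence $\nu\le C\log\log N/\sqrt{\log N}$. $\square$

It remains to check the eigenvalues inherited from the base.

**Lemma 3.2.** *If $P$ is the regular right-angled dodecahedron, then $\lambda_1(\mathcal O)\ge1$.*

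*Proof.* The spectrum of $\mathcal O$ is the union of the Dirichlet and Neumann spectra of $P$. The Dirichlet spectrum lies in $[1,\infty)$, by comparison with $\mathbb H^3$.

For the Neumann spectrum we use the Klein model. Adjacent unit face normals of a Euclidean regular dodecahedron have inner product $5^{-1/2}$. The hyperbolic dihedral angles are therefore right angles when the Euclidean inradius is $5^{-1/4}$. Writing $\gamma$ for the golden ratio, the vertices are $\gamma^{-3/2}(\pm1,\pm1,\pm1)$ and the cyclic permutations of $\gamma^{-3/2}(0,\pm\gamma^{-1},\pm\gamma)$. The Euclidean circumradius $R$ satisfies $R^2=3(\sqrt5-2)$.

The symmetry group of $P$ is generated by reflections, each conjugate to the reflection in a coordinate plane. Each eigenspace therefore contains a nonzero function $f$ that is either odd across a coordinate plane or invariant under all symmetries.

Suppose that $f$ is odd. The largest hyperbolic distance $T$ from the coordinate plane to a point of $P$ is attained at a vertex, and
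$$\sinh^2T=\frac{\gamma^{-1}}{1-R^2}<2.12.$$
So $T<1.18$ and $T\tanh T<1$. By convexity and symmetry, each half of $P$ is foliated by segments $[0,T']$ perpendicular to the plane, with $T'\le T$. The volume density along them is $\cosh^2t$. On such a segment put $v=f\cosh t$. Since $v(0)=0$, we have $v(T')^2\le T'\int v'^2$, and so
$$\int_0^{T'}(f'^2-f^2)\cosh^2t\,dt=\int_0^{T'}v'^2\,dt-v(T')^2\tanh T'\ge0.$$
Thus the eigenvalue is at least $1$.

Suppose that $f$ is invariant and nonconstant. Then it has mean zero on a fundamental tetrahedron for the symmetries, whose Euclidean diameter is $R$. In the Klein model, $d\mathrm{vol}=(1-|y|^2)^{-2}dy$ and $|\nabla f|^2d\mathrm{vol}\ge|\nabla_{\rm Euc}f|^2dy$. A convex Euclidean domain of diameter $R$ has first nonzero Neumann eigenvalue at least $\pi^2/R^2$ [PW, Be]. Let $\bar f$ be the Euclidean mean of $f$ on the tetrahedron. Then
$$\int f^2\,d\mathrm{vol}\le\int(f-\bar f)^2\,d\mathrm{vol}\le\frac{R^2}{\pi^2(1-R^2)^2}\int|\nabla f|^2\,d\mathrm{vol}.$$
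The constant is less than $0.85$, so the eigenvalue again exceeds $1$. $\square$

*Proof of Theorem 1.1 assuming Theorem 1.3.* Take $P$ to be the dodecahedron, and choose an action satisfying the conclusion of Proposition 3.1. Zero is not a new eigenvalue, so $M$ is connected. Lemma 3.2 then gives the lower bound on $\lambda_1(M)$. For the upper bound, $M$ contains two disjoint embedded balls of radius $r=c\ell$, each with first Dirichlet eigenvalue $1+\pi^2/r^2$. The min-max principle gives $\lambda_1(M)\le1+C/\log V$. $\square$

### 3.2 The random action

Reduce the matrices $p_s$ modulo a prime of $K$ with large residue field $\mathbb F_q$. Put
$$X=\mathrm{SL}(\mathbb F_q^4\otimes\mathbb F_q^3),\qquad k=\big\lceil e^{\sqrt{\log q}}\big\rceil,\qquad\ell=\Big\lfloor\frac{\sqrt{\log q}}{10\log|S|}\Big\rfloor.$$
Then $N=|X|\asymp q^{143}$, $N\le q^{143}$, and $|S|^\ell\le k^{1/10}$. For $s\in S$, define a homomorphism $\iota_s:\mathrm{SL}_3(\mathbb F_q)\to X$ and a three-dimensional subspace $L_s$ by
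$$\iota_s(g)=(1-p_s)\otimes1+p_s\otimes g,\qquad L_s=\mathrm{im}(p_s)\otimes\mathbb F_q^3.$$
The images of $\iota_s$ and $\iota_t$ commute when $s$ and $t$ are adjacent. The image of $\iota_t$ preserves $L_s$ for all $t\in\mathrm{st}(s)$.

A **template** is a family of involutions
$$\tau_{s,\alpha}=\iota_s(g_{s,\alpha}\tau g_{s,\alpha}^{-1}),\qquad s\in S,\quad1\le\alpha\le k.$$
It defines averaging operators $Q_sf(x)=\frac1k\sum_\alpha f(x\tau_{s,\alpha})$. For a word $u=s_1\cdots s_n$, put $Q_u=Q_{s_1}\cdots Q_{s_n}$. A word is **small** if its set of letters is small.

**Proposition 3.3.** *There is a constant $m_0$ such that, for all large $q$, some template has the following two properties.*

**(A)** *If $s_1\cdots s_n$ is a reduced word with $n\le2\ell$ that represents an element outside $W_{\mathrm{st}(s)}$, then $\tau_{s_1,\alpha_1}\cdots\tau_{s_n,\alpha_n}L_s\ne L_s$ for all $\alpha_1,\dots,\alpha_n$.*

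**(B)** *Call a word **mixing** if it is not a concatenation of at most $m_0$ small words. If $u$ is mixing and has length at most $\ell$, then the norm of $Q_u$ on $\ell^2_0(X)$ is at most $k^{-1/3}$.*

We prove this in Section 3.4. Until then, fix such a template.

A **label** is a pair $(s,L)$, where $s\in S$ and $L$ is a three-dimensional subspace of $\mathbb F_q^{12}$. Let $\mathcal A$ be the set of labels, and let $\xi$ be uniform on $\Omega=\{1,\dots,k\}^{\mathcal A}$. Define
$$x\cdot s=x\,\tau_{s,\,\xi(s,\,xL_s)}.\tag{3.1}$$
For $t\in\mathrm{st}(s)$, the move $x\mapsto x\cdot t$ does not change $xL_s$. It follows that each map (3.1) is an involution, and that the maps of adjacent faces commute. So (3.1) defines an action of $W$.

For the same reason, a wall $H=gH_s$ has a well-defined label as seen from $x$:
$$a(x,H;\xi)=(s,(x\cdot g)L_s).$$
Applying (A) to a reduced word for $g^{-1}g'$ gives the key property of the model:
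$$\text{for every }x\text{ and }\xi,\text{ distinct walls in }\mathcal W_\ell\text{ have distinct labels.}\tag{3.2}$$
Likewise, if $x\cdot w=x$ and $|w|\le\ell$, then (A) forces $w\in\bigcap_sW_{\mathrm{st}(s)}=\{1\}$. This proves part (1) of Theorem 1.3.

### 3.3 The proof of Theorem 1.3

Let the $A_w$ act on $\mathcal K$, and put $A=\sum_{|w|\le\ell}A_w\otimes\pi(w)$. We regard this random operator as a single operator on $L^2(X\times\Omega;\mathcal K)$, with the uniform probability measure. Let $\mathcal H_D$ consist of the functions $\Phi(x,\xi)$ that have mean zero in $x$ for each $\xi$, and degree at most $D$ in $\xi$ for each $x$. Each move (3.1) reads one coordinate of $\xi$, so $A\mathcal H_D\subset\mathcal H_{D+\ell}$.

**Proposition 3.4.** *If $1\le D\le(\log q)^2$ and $\Phi,\Psi\in\mathcal H_D$ are unit vectors, then $|\langle A\Psi,\Phi\rangle|\le C\ell^CD$.*

*Proof of Theorem 1.3(2) assuming Proposition 3.4.* Take $m=\lceil73\log q\rceil$ and $D=(m+1)\ell$, and let $\Lambda=C\ell^CD$ be the bound in the proposition. For a deterministic vector $f\in\mathcal K\otimes\ell^2_0(X)$, the functions $Af,\dots,A^{m+1}f$ all belong to $\mathcal H_D$. Applying the proposition to consecutive pairs gives
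$$\mathbb E\|A^{m+1}f\|^2\le\Lambda^{2m}\,\mathbb E\|Af\|^2.$$
The adjoint $A^*$ satisfies the same hypotheses as $A$. Splitting into real and imaginary parts, we may therefore assume that $A$ is self-adjoint. Summing over an orthonormal basis,
$$\mathbb E\|A\|^{2m+2}\le\Lambda^{2m}\,\mathbb E\|A\|_{HS}^2\le\Lambda^{2m}N|S|^{2\ell+2}\le\Lambda^{2m}q^{144}.$$
By Markov's inequality, $\mathbb P(\|A\|\ge e\Lambda)\le q^{-2}$. Since $\Lambda\le(\log N)^C$, this proves (1.1). $\square$

We now prove Proposition 3.4. For $H\in\mathcal W_\ell$, define the **influence** $\beta_\Phi(H)\ge0$ by
$$\beta_\Phi(H)^2=2\,\mathbb E\sum_{a\in\mathcal A}\mathbf 1[a(x,H;\xi)=a]\,\|\nabla_a\Phi(x,\xi)\|_{\mathcal K}^2.$$
By (3.2) and (2.6),
$$\sum_{H\in\mathcal W_\ell}\beta_\Phi(H)^2\le2D.\tag{3.3}$$
The same holds for $\Psi$.

Fix $w$ with straight word $s_1\cdots s_n$, where $n\le\ell$. Put $b_0=b'_{n+1}=1$, and for $1\le i,j\le n$ put
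$$b_i=\beta_\Phi(s_1\cdots s_iH_{s_i}),\qquad b'_j=\beta_\Psi(s_n\cdots s_jH_{s_j}).$$
For $0\le i\le n$ and $1\le j\le n+1$, call $(i,j)$ a **mixing pair** if $i<j$ and the word $s_{i+1}\cdots s_{j-1}$ is mixing.

**Lemma 3.5.** *With this notation,*
$$|\langle(A_w\otimes\pi(w))\Psi,\Phi\rangle|\le e^{-d(w)}\sum_{(i,j)\text{ not mixing}}b_ib'_j+C\ell^2k^{-1/3}.$$

*Proof.* Choose $x_0\in X$, $\xi'\in\Omega$ and $\alpha_1,\dots,\alpha_n\in\{1,\dots,k\}$ independently and uniformly. Put
$$x_i=x_{i-1}\tau_{s_i,\alpha_i},\qquad a_i=(s_i,x_{i-1}L_{s_i})=(s_i,x_iL_{s_i}).$$
The labels $a_1,\dots,a_n$ are distinct. Indeed, if $s_i=s_j$ with $i<j$, then $s_{i+1}\cdots s_{j-1}\notin W_{\mathrm{st}(s_i)}$ because the word is reduced, and (A) applies.

Let $\xi^{[i,j]}$ be obtained from $\xi'$ by overwriting the coordinates $a_i,\dots,a_j$ with $\alpha_i,\dots,\alpha_j$; for an empty interval it equals $\xi'$. Under $\xi^{[1,i]}$, the first $i$ moves from $x_0$ visit $x_1,\dots,x_i$. We pass from $\xi^{[1,i-1]}$ to $\xi^{[1,i]}$ by resampling the coordinate
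$$a_i=a(x_0,s_1\cdots s_iH_{s_i};\xi^{[1,i-1]}).$$
This coordinate is located by reading other coordinates only. By induction, each pair $(x_0,\xi^{[1,i]})$ is uniform on $X\times\Omega$. The construction is symmetric under reversal of the word, so each pair $(x_n,\xi^{[j,n]})$ is uniform too.

Define $\phi_0=\Phi(x_0,\xi')$, $\psi_{n+1}=\Psi(x_n,\xi')$, and
$$\phi_i=\Phi(x_0,\xi^{[1,i]})-\Phi(x_0,\xi^{[1,i-1]}),\qquad\psi_j=\Psi(x_n,\xi^{[j,n]})-\Psi(x_n,\xi^{[j+1,n]}).$$
By the resampling description, their $L^2$ norms are $\|\phi_i\|=b_i\le2$ and $\|\psi_j\|=b'_j\le2$. Telescoping gives
$$\langle(A_w\otimes\pi(w))\Psi,\Phi\rangle=\sum_{i=0}^n\sum_{j=1}^{n+1}\mathbb E\langle A_w\psi_j,\phi_i\rangle.$$
For pairs that are not mixing we apply the Cauchy–Schwarz inequality. It remains to show that each mixing pair contributes at most $Ck^{-1/3}$.

Let $(i,j)$ be a mixing pair, and let $u=s_{i+1}\cdots s_{j-1}$. The increment $\phi_i$ is a function of $(x_i,\alpha_1,\dots,\alpha_i,\xi')$, and $\psi_j$ is a function of $(x_{j-1},\alpha_j,\dots,\alpha_n,\xi')$. Average out the displayed $\alpha$'s to obtain functions $\bar\phi,\bar\psi$ on $X\times\Omega$. The point $x_i$ is uniform and independent of $(\alpha_1,\dots,\alpha_n,\xi')$. Averaging the remaining $\alpha$'s therefore yields
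$$\mathbb E\langle A_w\psi_j,\phi_i\rangle=\langle(A_w\otimes Q_u)\bar\psi,\bar\phi\rangle.$$
Split $\bar\phi$ and $\bar\psi$ into their means in $x$ and their mean-zero parts. By (B), the right side has modulus at most
$$4k^{-1/3}+2\,\|\mathbb E[\phi_i\mid\xi']\|.\tag{3.4}$$

The last term vanishes for $i=0$. For $i\ge1$, fix $\alpha_1,\dots,\alpha_{i-1}$ and average $\phi_i$ over $\alpha_i$. The result is
$$Z(x_0,\xi')=-(\nabla_{a_i}\Phi)(x_0,\xi^{[1,i-1]}).$$
Here $a_i$ depends only on $x_0$. The Efron–Stein component $Z_T(x_0,\cdot)$ vanishes unless $|T|\le D$ and $a_i\in T$. As $x_0$ varies, $a_i$ is uniform over the labels of type $s_i$, of which there are more than $q$. By orthogonality and Cauchy–Schwarz,
$$\|\mathbb E_{x_0}Z\|^2=\sum_T\|\mathbb E_{x_0}Z_T\|^2\le\frac Dq\sum_T\|Z_T\|^2=\frac Dq\|Z\|^2.$$
Averaging over $\alpha_1,\dots,\alpha_{i-1}$ shows that the last term of (3.4) is at most $4\sqrt{D/q}\le k^{-1/3}$. $\square$

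Summed over $|w|\le\ell$, the error terms in Lemma 3.5 total at most $C\ell^2|S|^{\ell}k^{-1/3}=o(1)$. The next two lemmas bound the remaining terms.

**Lemma 3.6.** *The sum of $e^{-d(w)}b_ib'_j$, over $|w|\le\ell$ and non-mixing pairs with $i<j$, is at most $C\ell^CD$.*

*Proof.* Write $w=g\,u\,g'^{-1}$, with $g=s_1\cdots s_i$, $u=s_{i+1}\cdots s_{j-1}$ and $g'=s_n\cdots s_j$. The triple $(g,u,g')$ determines $(w,i,j)$. The word $u$ is a concatenation of at most $m_0$ small words. By (2.5) and (2.4), the sum is at most $C\ell^{2m_0}\Sigma_\Phi\Sigma_\Psi$, where
$$\Sigma_\Phi=1+\sum_{|g|\le\ell}\sum_se^{-d(g)}\beta_\Phi(gH_s).$$
If $gH_s=H$, then $d(go,H)\le C$. So (2.3) gives
$$\sum_{(g,s):\,|g|\le\ell,\ gH_s=H}e^{-d(g)}\le C\ell^2e^{-d(o,H)}.\tag{3.5}$$
By Cauchy–Schwarz, (2.2) and (3.3),
$$\Sigma_\Phi\le1+C\ell^2\sum_{H\in\mathcal W_\ell}e^{-d(o,H)}\beta_\Phi(H)\le C\ell^{5/2}\sqrt D.$$
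The same bound holds for $\Sigma_\Psi$. $\square$

**Lemma 3.7.** *The sum of $e^{-d(w)}b_ib'_j$, over $|w|\le\ell$ and pairs with $j\le i$, is at most $C\ell^5D$.*

*Proof.* This time write $w=g\,u\,g'^{-1}$, with $g=s_1\cdots s_{j-1}$, $u=s_j\cdots s_i$ and $g'=s_n\cdots s_{i+1}$. Then $b_i=\beta_\Phi(guH_{s_i})$ and $b'_j=\beta_\Psi(g'u^{-1}H_{s_j})$. Both $(g,u)$ and $(g',u^{-1})$ are aligned. By (2.5), the sum is at most
$$C\sum_{|u|\le\ell}e^{-d(u)}B_\Phi(u)B_\Psi(u^{-1}),\qquad B_\Phi(u)={\sum_{g,s}}'\,e^{-d(g)}\beta_\Phi(guH_s).$$
The prime restricts the sum to those $g$ for which $|g|,|gu|\le\ell$ and $(g,u)$ is aligned.

Introduce the weight $\kappa(h,s)=e^{d(o,hH_s)-d(h)}$. The triangle inequality, and (2.3) applied to the planes $uH_s$, give
$${\sum_{g,s}}'\,\frac{e^{-2d(g)}}{\kappa(gu,s)}\le e^{d(u)}\sum_{|g|\le\ell}\sum_se^{-d(g)-d(g^{-1}o,\,uH_s)}\le C\ell^2e^{d(u)}.$$
Hence, by Cauchy–Schwarz,
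$$e^{-d(u)}B_\Phi(u)^2\le C\ell^2{\sum_{g,s}}'\,\kappa(gu,s)\,\beta_\Phi(guH_s)^2.$$
Now sum over $u$. Each element $h=gu$ occurs at most $C\ell$ times. By (3.5), the weights $\kappa(h,s)$ belonging to a single wall add up to at most $C\ell^2$. Using (3.3), we obtain
$$\sum_{|u|\le\ell}e^{-d(u)}B_\Phi(u)^2\le C\ell^5D.$$
The same holds for $\Psi$. One more application of Cauchy–Schwarz finishes the proof. $\square$

Lemmas 3.5–3.7 together prove Proposition 3.4.

### 3.4 The proof of Proposition 3.3

Choose the elements $g_{s,\alpha}\in\mathrm{SL}_3(\mathbb F_q)$ independently and uniformly. We show that (A) and (B) each hold with probability $1-o(1)$.

*Proof of (A).* Fix $s$, a reduced word $w=s_1\cdots s_n\notin W_{\mathrm{st}(s)}$ with $n\le2\ell$, and indices $\alpha_1,\dots,\alpha_n$. Repetitions among the indices are allowed. The product preserves $L_s$ exactly when
$$((1-p_s)\otimes1)\,\tau_{s_1,\alpha_1}\cdots\tau_{s_n,\alpha_n}\,(p_s\otimes1)=0.\tag{3.6}$$
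The entries on the left are polynomials of degree at most $3n$ in at most $n$ of the matrices $g_{t,\alpha}$. When all these matrices equal the identity, the left side is
$$(1-p_s)\rho(w)p_s\otimes\mathrm{diag}(1,1,0).$$

Over $K$ this matrix is nonzero, since $w$ does not preserve $H_s$. After clearing denominators, a nonzero entry is an algebraic integer whose norm is at most $e^{Cn}<q$ in absolute value. It therefore remains nonzero in $\mathbb F_q$. By Lemma 2.3, (3.6) has probability at most $C\ell^2/q$. There are at most $(|S|k)^{2\ell+2}\le q^{1/2}$ cases, so a union bound proves (A). $\square$

For (B), let $\Pi_s$ be the projection of $\ell^2(X)$ onto the functions that are right-invariant under $\iota_s(\mathrm{SL}_3(\mathbb F_q))$. For a word $u=s_1\cdots s_n$, put $\Pi_u=\Pi_{s_1}\cdots\Pi_{s_n}$.

**Lemma 3.8.** *For a suitable $m_0$, every mixing word $u$ of length at most $\ell$ satisfies $\|\Pi_u\|\le Cq^{-1/2}$ on $\ell^2_0(X)$.*

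*Proof.* We begin in characteristic zero. Let $J$ be large. For distinct indices $a,b,c$, and any $y,z\in M_4(\mathbb R)$,
$$[y\otimes E_{ab},\,z\otimes E_{bc}]=yz\otimes E_{ac}.$$
Since the $p_s$ with $s\in J$ generate $M_4(\mathbb R)$, the elements $p_s\otimes E_{ab}$, with $s\in J$ and $a\ne b$, generate the Lie algebra $\mathfrak{sl}_{12}$.

Put $N_s=p_s\otimes E_{12}$. Consider the span of the conjugates of the $N_s$, $s\in J$, under the group generated by the $\iota_t(\mathrm{SL}_3(\mathbb Z))$, $t\in J$. This span is invariant under conjugation by the unipotent matrices $1+p_t\otimes E_{ab}$, and hence under $\mathrm{ad}(p_t\otimes E_{ab})$. It is thus a nonzero ideal, so it equals $\mathfrak{sl}_{12}$. Consequently there are a word $v_J=t_1\cdots t_L$ in the letters of $J$ and matrices $g_i\in\mathrm{SL}_3(\mathbb Z)$ such that the vectors
$$Y_i=\mathrm{Ad}\big(\iota_{t_1}(g_1)\cdots\iota_{t_i}(g_i)\big)N_{t_i}\tag{3.7}$$
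span $\mathfrak{sl}_{12}$. Fix these data for each large $J$. The vectors still span modulo all but finitely many primes.

Cut $u$ from the left into maximal small blocks, and group consecutive blocks in pairs. Each pair has a large set of letters. If $m_0$ is large enough, some large set $J$ occurs for at least as many pairs as $v_J$ has letters. Then $v_J$ is a subsequence of $u$.

Write $u=s_1\cdots s_n$, and define
$$\Theta(g_1,\dots,g_n)=\iota_{s_1}(g_1)\cdots\iota_{s_n}(g_n)\qquad\text{on }\mathrm{SL}_3(\mathbb F_q)^n.$$
The operator $\Pi_u$ is right convolution by the law of $\Theta$. Define $Y_1,\dots,Y_n$ for the word $u$ as in (3.7). Setting $g_i=1$ off the subsequence $v_J$, we find a set $I$ of $143$ indices and a point at which $(Y_i)_{i\in I}$ is linearly independent. Call a point **regular** if it has this property. By Lemma 2.3, applied to a minor, all but a proportion $C\ell^2/q$ of the points are regular.

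For $z\in\mathbb F_q^I$, let $g^z$ be obtained from $g$ by replacing $g_i$ with $g_i(1+z_iE_{12})$ for each $i\in I$. Then
$$\partial_{z_i}\Theta(g^z)=Y_i(g^z)\,\Theta(g^z).$$
For fixed $g$ and $x$, a solution $z$ of $\Theta(g^z)=x$ with $g^z$ regular is therefore isolated. These equations have degree at most $143$ in $143$ variables, so Bézout's inequality bounds the number of such solutions by a constant. If $g$ and $z$ are independent and uniform, then $g^z$ is uniform. Hence
$$\mu(x):=\mathbb P\big(\Theta(g)=x,\ g\text{ regular}\big)\le Cq^{-143}\le C/N.$$

We finish with the multiplicity argument of Sarnak and Xue [SX]. Right convolution by $\mu$ has squared Hilbert–Schmidt norm $N\sum_x\mu(x)^2\le C$. It commutes with left translations, so each of its singular values on $\ell^2_0(X)$ has multiplicity at least $(q-1)/2$. Its norm there is at most $Cq^{-1/2}$. The points that are not regular add at most $C\ell^2/q$. $\square$

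*Proof of (B).* The expectation $\mathbb EQ_s$ is the average over a conjugacy class of $\iota_s(\mathrm{SL}_3(\mathbb F_q))$. By Schur's lemma and Lemma 2.4, $\|\mathbb EQ_s-\Pi_s\|\le5/q$. Moreover, $Q_s$ is an average of $k$ independent self-adjoint contractions. As in the Alon–Roichman theorem [AR], it is concentrated about its mean: the matrix Hoeffding inequality [T, Theorem 1.3] gives
$$\mathbb P\big(\|Q_s-\mathbb EQ_s\|\ge t\big)\le2Ne^{-kt^2/32}.$$
With probability $1-o(1)$, we therefore have $\|Q_s-\Pi_s\|\le k^{-2/5}$ for all $s$. On this event, Lemma 3.8 bounds the norm in (B) by $Cq^{-1/2}+\ell k^{-2/5}\le k^{-1/3}$. $\square$

This completes the proofs of Theorems 1.3 and 1.1.

## 4. Strong Convergence

We use the classification of the irreducible unitary representations of $G=\mathrm{PSL}_2(\mathbb C)$ [Kn, Chapter XVI]. A nontrivial one either is weakly contained in $\lambda_G$, or is a complementary series representation $\pi_\nu$ with $0<\nu<1$. The representation $\pi_\nu$ has a unit vector fixed by the stabilizer of $o$, with matrix coefficient $\varphi_\nu(d(o,go))$. If $\pi_\nu$ occurs in $L^2(\Gamma\backslash G)$, then $1-\nu^2$ is a Laplace eigenvalue of $\Gamma\backslash\mathbb H^3$.

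The next lemma follows the argument of Cowling, Haagerup and Howe [CHH].

**Lemma 4.1.** *If $F\in C_c(G)$ is supported in $\{g:d(o,go)\le r\}$, then $\|\pi_\nu(F)\|\le e^{\nu r}\|\lambda_G(F)\|$.*

*Proof.* The convolution power $F_m=(F^**F)^{*m}$ is supported in $\{g:d(o,go)\le2mr\}$, and
$$\|F_m\|_2\le\|\lambda_G(F)\|^{2m-1}\|F\|_2.$$
Let $v$ be a unit vector in the span of the translates of the spherical vector. Its matrix coefficient is at most $C_ve^{-(1-\nu)d(o,go)}$ in modulus, so it has $L^2$ norm at most $C'_ve^{2m\nu r}$ on the support of $F_m$. By Jensen's inequality and Cauchy–Schwarz,
$$\|\pi_\nu(F)v\|^{2m}\le\langle\pi_\nu(F_m)v,v\rangle\le C'_ve^{2m\nu r}\|\lambda_G(F)\|^{2m-1}\|F\|_2.$$
Take $2m$-th roots and let $m\to\infty$. Such vectors $v$ are dense in the unit sphere. $\square$

*Proof of Theorem 1.4.* The representation $R_\Gamma$ is a direct sum of nontrivial irreducible representations. By Theorem 1.1, the complementary series among them have $\nu=o(1)$, uniformly. Lemma 4.1 gives $\limsup\|R_\Gamma(F)\|\le\|\lambda_G(F)\|$.

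For the reverse inequality, realize $\lambda_G$ by right translations, and fix $f\in C_c(G)$. Since the injectivity radius tends to infinity, the supports of $f$ and $\lambda_G(F)f$ eventually embed in $\Gamma\backslash G$. Periodization then preserves both norms, and it intertwines the two actions. The constant components of the periodized functions have norm $O(V^{-1/2})$. Thus
$$\liminf\|R_\Gamma(F)\|\ge\|\lambda_G(F)f\|_2/\|f\|_2.$$
Taking the supremum over $f\neq0$ completes the proof. $\square$

**Remark 4.2.** The representations $\pi$ do not converge strongly to the regular representation of the discrete group $W$. Indeed, functions of $xL_s$ are invariant under the nonamenable group $W_{\mathrm{st}(s)}$. These vectors create no outliers for the Laplacian because planes grow at exactly half the exponential rate of $\mathbb H^3$. This is how dimension three enters, through Lemma 2.2.

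## 5. Application to Brownian Motion

Let $B_t$ be Brownian motion on $M$, with generator one half of the Laplace–Beltrami operator. Let $\delta_M(y,t)$ be the total variation distance between the law of $B_t$, started at $y$, and normalized volume. Lubetzky and Peres [LP] showed for graphs, and Golubev and Kamber [GK] for surfaces, that an optimal spectral gap forces a cutoff. Their argument now applies in dimension three.

**Theorem 5.1.** *Along the sequence of Theorem 1.1, for every fixed $\epsilon\in(0,1)$,*
$$\inf_y\delta_M\Big(y,\frac{1-\epsilon}2\log V\Big)\to1,\qquad\sup_y\delta_M\Big(y,\frac{1+\epsilon}2\log V\Big)\to0.$$
*The first limit holds for every sequence of closed hyperbolic three-manifolds with $V\to\infty$.*

*Proof.* The heat kernel of $\mathbb H^3$ at distance $r$ is
$$(2\pi t)^{-3/2}\frac r{\sinh r}\,e^{-t/2-r^2/2t}.$$
So the lifted motion is at distance $t+O(\sqrt t)$ from its starting point, in probability, and its direction is uniform and independent of that distance. At time $\frac{1-\epsilon}2\log V$, it lies with probability $1-o(1)$ in a ball of volume $o(V)$. This proves the first limit.

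For the second, note that the density $f$ of $B_1$ satisfies $\|f\|_{L^2(M)}\le C$, because the injectivity radius is bounded below. The remaining motion averages $f$ over spheres of random radius $r$. With probability $1-o(1)$, this radius lies between $(\frac12+\frac\epsilon4)\log V$ and $2\log V$.

By (2.1) and Theorem 1.1, averaging over spheres of radius $r\ge1$ has norm at most $Cre^{-(1-o(1))r}$ on $L^2_0(M)$. For the radii above, the averaged density is therefore within
$$C\sqrt V\,re^{-(1-o(1))r}\le V^{-\epsilon/4+o(1)}$$
of the uniform density in $L^1(M)$. All these estimates are uniform in the starting point. $\square$
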